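\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\I}{\mathrm{i}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Arctic curves and rigidity of limit shapes]{Arctic curves of lozenge tilings and rigidity of limit shapes for arbitrary boundary values}
\author{Claude}
\date{Autonomous unpublished manuscript}

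\begin{document}

\begin{abstract}
We prove that the height function of a uniformly random lozenge tiling of a simply connected region of diameter $N$ stays within $C(\log N)^5$ of its limit shape with high probability. The boundary values may be those of any tiling of the plane, the constant depends neither on them nor on the region, and nothing is assumed about the arctic curve. The error previously known for general boundary values was $N(\log N)^{-c}$, and for generic polygons it was $N^\delta$. As a consequence, the boundary of a frozen corner follows the arctic curve to within $N^{1/3}(\log N)^8$. The proof combines barriers built from an oscillation theorem for totally nonnegative matrices with a doubling of variables that avoids any analysis of the arctic curve.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}
The height function of a large random tiling is close to a deterministic \emph{limit shape}, the minimizer of a surface tension functional \cite{CKP}, \cite{KOS}. Its facets are separated from the rough region by \emph{arctic curves}, the first example being the circle of Jockusch, Propp and Shor \cite{JPS}.

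A great deal is now known about these curves as geometric objects. For natural polygonal domains they are algebraic \cite{KO}, \cite{ADPZ}. For the Aztec diamond and certain hexagons with (quasi-)periodic weights they are the loci where a meromorphic differential acquires a multiple zero \cite{BB23}, \cite{BB24}, and Piorkowski \cite{P} used this to find their equations and degrees. He also points out that no such description is available for general domains, and that in some models the phases have been defined only through the limit shape.

This raises the question of how accurately the limit shape and its arctic curve describe the random tiling when no explicit formula is at hand. The variational principle gives an error $o(N)$ for the height function on a region of diameter $N$. The expected error is logarithmic, since the fluctuations are predicted to be those of a Gaussian free field \cite{KO}.

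For uniform lozenge tilings the following was known. Aggarwal \cite{A} proved the bound $N(\log N)^{-c}$ for general boundary values. He also proved the bound $N^{1-c}$ for limit shapes without facets, building on work of Laslier and Toninelli \cite{LT}. Huang \cite{H1} and Aggarwal and Huang \cite{AH} obtained the bound $N^\delta$, for every $\delta>0$, for polygons whose arctic curves avoid certain degenerate configurations such as tacnodes. Finer results on fluctuations are available for polygons and for gluings of trapezoids \cite{Pe}, \cite{H2}, \cite{BGG}. The sharp results rest on the special structure of these domains.

\medskip

In the present paper we prove that, with high probability,
\begin{align}\label{Formula}
\sup\big|\,\textbf{height function}-\textbf{limit shape}\,\big|\le C(\log N)^5
\end{align}
for every simply connected region of every lozenge tiling of the plane, see Theorem~\ref{Main}. The boundary can be arbitrarily rough, and the arctic curve can have any number of components and singularities, on any scale. The height fluctuations are unbounded already for the hexagon \cite{Pe}, so the right-hand side cannot be replaced by a constant.

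The proof has two parts. The first is a maximum principle for random tilings with error $O(\log^2N)$, uniformly in the slope. To a smooth function $\varphi$ we attach edge weights for which $\sin(\pi\varphi)$ solves the transfer equation of the model exactly. An oscillation theorem then shows that the tiling with these weights follows $\varphi$. This controls the error wherever the limit shape is smooth on a large scale.

The second part deals with all remaining points at once. We compare the tiling with all translates of the limit shape and charge a logarithmic penalty for the translation. For the best translate, the first part places the largest error at a point where the limit shape is \emph{not} smooth on a large scale. The optimality of the translate forces it to be smooth there.

\medskip

Several ingredients are borrowed. Swapping arguments for random surfaces are due to Sheffield \cite{Sh}, and barriers were used for tilings in \cite{LT}, \cite{A}, \cite{AH}. Weights adapted to a limit shape appear in Kenyon's work on T-graphs \cite{K}. The counting of sign changes follows Gantmacher and Krein \cite{GK}. Doubling of variables comes from the theory of viscosity solutions \cite{CIL}, and the conformal structure of the rough region from \cite{KO}, \cite{ADPZ}. Savin's small perturbation theorem \cite{Sa} was applied to limit shapes in \cite{DS}.

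\subsection{Overview of the paper}
In Section~\ref{Sect:Model} we describe the model and state the main result.

In Section~\ref{Sect:Definition} we define the intrinsic metric of a slope and the weights attached to a smooth function.

In Section~\ref{Sect:Construction} we construct the barriers. The outcome is the maximum principle in Proposition~\ref{MaxPrinciple}.

In Section~\ref{Sect:Proof} we prove Theorem~\ref{Main}, and in Section~\ref{Sect:Arctic} we apply it to arctic curves.

\section{Lozenge tilings and limit shapes}\label{Sect:Model}
\subsection{Statement of the main result}
Consider the triangular lattice on $\Z^2$ with edge directions
\[
e_1=(-1,0),\qquad e_2=(1,1),\qquad e_3=(0,-1).
\]
We call the points $(t,x)\in\Z^2$ \emph{sites} and the lines $\{t=\text{const}\}$ \emph{rows}. `Left' means smaller $x$. A \emph{height function} is a map $H\colon\Z^2\to\Z$ with
\[
H(v+e_j)-H(v)+\delta_{j3}\in\{0,1\},\qquad j=1,2,3,
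\]
extended affinely to each triangle. Up to an additive constant, height functions are the same as lozenge tilings. If we put a particle at $(t,x)$ whenever $H(t,x)=H(t,x-1)+1$, we obtain nonintersecting paths with steps $(1,0)$ and $(1,1)$.

To a slope $s\in\R^2$ we associate the angles $\theta_j(s)=\pi(s\cdot e_j+\delta_{j3})$, whose sum is $\pi$. The gradient of a height function lies in the triangle $\cT=\{s\colon\theta_1,\theta_2,\theta_3\ge0\}$. The surface tension is the convex function
\[
\sigma(s)=\frac1\pi\sum_{j=1}^3\int_0^{\theta_j(s)}\log(2\sin u)\,du,\qquad s\in\cT.
\]

Let $\Omega$ be the interior of a finite union of lattice triangles, and assume that it is simply connected. Let $H_0$ be any height function on the plane. We denote by $H$ a uniformly random height function which equals $H_0$ outside $\Omega$. The \emph{limit shape} $h$ is the minimizer of $\int_\Omega\sigma(\nabla h)$ among Lipschitz functions with gradient in $\cT$ which equal $H_0$ outside $\Omega$. No rescaling is performed.

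\begin{theorem}\label{Main}
For every $\kappa>0$ there is a constant $C$ such that for all $N\ge2$, all $\Omega$ of diameter at most $N$ and all $H_0$,
\[
\mathbb P\Big(\sup_\Omega|H-h|>C(\log N)^5\Big)\le N^{-\kappa}.
\]
\end{theorem}

\begin{remark}
We assume that the boundary values extend to a height function on the plane. This is automatic for convex $\Omega$, but can fail if, for instance, $\Omega$ has a narrow slit. We have not tried to optimize the exponent $5$.
\end{remark}

The minimizer $h$ is unique \cite{CKP}, \cite{DS}. By the usual argument with maxima and minima, minimizers with ordered boundary values are therefore ordered. Moreover, $h$ is a viscosity solution in the following sense. If a smooth $\varphi$ with gradient in the interior $\cT^\circ$ touches $h$ from below at a point of $\Omega$, then
\begin{align}\label{EL}
\dv\nabla\sigma(\nabla\varphi)=\sum_{j=1}^3\partial_{e_j}\log\sin\theta_j(\nabla\varphi)\le0
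\end{align}
at that point. Otherwise we could make the contact strict and lower the functional by replacing $h$ locally with $\max(h,\varphi+\eta)$. The reverse inequality holds for contact from above.

The model has two symmetries. The first permutes the $e_j$ cyclically and adds an integer linear function to $H$. The second is $H(v)\mapsto-H(-v)$, and shows that it suffices to bound $H-h$ from above.

Throughout, $N$ is large and the constants $c,C>0$ depend at most on $\kappa$. We use union bounds over $N^{C}$ events freely, increasing $\kappa$ as needed.

\subsection{Height models}
A \emph{height model} consists of a finite graph of sites, prescribed values at some sites, a constraint $H(v)-H(v')\in\{0,1\}$ for each suitably oriented pair of neighbours, and weights $X(v)>0$. An allowed function $H$ has probability proportional to $\prod_vX(v)^{H(v)}$. The uniform measure is the case $X\equiv1$.

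Vertex-disjoint paths in a planar directed network with positive edge weights also form a height model. The sites are the faces, and $H$ counts the paths to the left of a face. Two faces are neighbours if they lie on opposite sides of an edge or of a vertex. The occupation number of an edge is a difference of two heights, so the weight has the required form.

We use two standard facts, see \cite{Sh}.

\emph{Swapping.} Let $H,H'$ satisfy the constraints, and let $\mathcal C$ be a connected component of $\{H>H'\}$. The difference $H-H'$ changes by at most one between neighbours, so it vanishes at the sites adjacent to $\mathcal C$. Exchanging $H$ and $H'$ on $\mathcal C$ therefore preserves the constraints, and $\mathcal C$ becomes a component of $\{H<H'\}$.

\emph{Monotonicity.} The law of $H$ on a set of sites increases stochastically with the weights on the set and with the values at the adjacent sites.

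\section{Definition of the sine weights}\label{Sect:Definition}
\subsection{The intrinsic metric}
For $s\in\cT^\circ$ let $|\cdot|_s$ be the Euclidean norm in which $e_j$ has length $\sin\theta_j(s)$. Every lattice triangle then has the angle $\theta_j(s)$ opposite to the side $e_j$, and is inscribed in a circle of diameter one. We denote its area by $\cA_s$. Once $s$ is fixed, distances, derivatives and the balls $B_s(o,R)$ refer to this norm.

The triangles can be very degenerate, but they have the following uniform property:
\begin{align}\label{Interp}
\big|\nabla(\text{affine interpolant of }F)-\nabla F\big|\le C\sup|D^2F|
\end{align}
on the circumscribed disc. Indeed, affine functions restrict to trigonometric polynomials of degree one on the circle. Newton's formula bounds the interpolating polynomial by the $C^2$ norm of the data, however close the nodes are. Applying this to $F$ minus a tangent plane gives \eqref{Interp}.

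For $\varphi(v)=s\cdot v+w(v)$ we write the operator in \eqref{EL} as $2\pi\cA_s\,\cM_sw$, where
\[
\cM_sw=\dv J(\nabla w)=\sa(\nabla w):D^2w,\qquad J(p)=\frac1{2\pi\cA_s}\sum_{j}e_j\log\sin\theta_j(s+p),
\]
and $\sa=DJ$. In what follows $c_0>0$ is a small absolute constant.

\begin{lemma}\label{LemMetric}
If $|p|_s\le100c_0$, then $s+p\in\cT^\circ$ and $|\cdot|_{s+p}=|L_p\,\cdot|_s$. Here $L_0=I$, and each derivative of $p\mapsto L_p$ is bounded uniformly in $s$. Moreover,
\[
\sa(p)=\det L_p\,(L_p^TL_p)^{-1},\qquad \tfrac12I\le\sa(p)\le2I.
\]
If $\theta_3(s)\ge\pi/4$, then $|s|_s\le C$, and the derivative of $v\mapsto s\cdot v$ in the unit direction of increasing $x$ lies in $[\frac14,2]$.
\end{lemma}

\begin{proof}
Place the triangle on the circle $|z|=\frac12$, so that the side $e_j$ subtends the arc $2\theta_j$. The map $\Phi_p(z)=z\exp(2\pi\I\,p\cdot z)$ changes this arc by $2\pi p\cdot e_j$, so it carries the triangle to the one of slope $s+p$. Thus $L_p$ is the linear part of the interpolant of $\Phi_p$, and \eqref{Interp} applied to the $p$-derivatives of $\Phi_p$ gives the bounds. The formula for $\sa$ follows from the cotangent identity $\sum_j\cot\theta_j\,e_je_j^T=2\cA_sI$, used for the slope $s+p$.

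Finally, $s\cdot v$ interpolates the function $(\arg z)/2\pi$, up to a constant, on an arc of length $2(\theta_1+\theta_2)\le3\pi/2$. So its gradient is bounded. Its derivative along rows is $(\pi-\theta_3)/(\pi\sin\theta_3)$.
\end{proof}

\subsection{Weights attached to a function}
Let $\varphi$ be a real function. For a point $q$ let $\vartheta_j(q)$ be the angles of the slope of the affine interpolant of $\varphi$ at $q$, $q+e_1$, $q-e_2$. We assume that they are positive and put $l_j=\log\sin\vartheta_j$.

\begin{definition}
The \emph{sine weights} of $\varphi$ on the two steps arriving at $q\in\Z^2$ are
\[
\omega_0(q)=\frac{\sin\vartheta_2(q)}{\sin\vartheta_3(q)}\ \text{ from }q+e_1,\qquad
\omega_1(q)=\frac{\sin\vartheta_1(q)}{\sin\vartheta_3(q)}\ \text{ from }q-e_2.
\]
\end{definition}

The identity $\sin\vartheta_2\,e^{\I\vartheta_1}+\sin\vartheta_1\,e^{-\I\vartheta_2}=\sin\vartheta_3$ shows that $g=\sin(\pi\varphi)$ solves the transfer equation
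\begin{align}\label{Transfer}
g(q)=\omega_0(q)\,g(q+e_1)+\omega_1(q)\,g(q-e_2).
\end{align}
Raising $H(t,x)$ by one moves a path from $(t,x+1)$ to $(t,x)$. The corresponding height model therefore has weights $X_\varphi$ given by
\begin{align}\label{Xphi}
\log X_\varphi(t,x)=(l_2-l_3)(t,x)+(l_3-l_1)(t,x+1)+(l_1-l_2)(t+1,x+1).
\end{align}

\begin{lemma}\label{LemCons}
Let $\varphi(v)=s\cdot v+w(v)$. Suppose that on $B_s(v,3)$ we have $|\nabla w|\le50c_0$, and that the derivatives of $w$ of orders $2,3,4$ are sufficiently small there. Then, with suprema over this ball,
\[
-\frac{\log X_\varphi(v)}{2\pi\cA_s}=\cM_sw(v)+O\big(|D^2w|^2+|D^3w|+|D^4w|\big).
\]
\end{lemma}

\begin{proof}
Let $p(q)$ be the gradient of the interpolant of $w$ on the triangle attached to $q$, and let $F(q)=J(p(q))$. By \eqref{Xphi}, the left-hand side is exactly the divergence of the affine interpolant of $F$ at $(t,x)$, $(t,x+1)$, $(t+1,x+1)$. By \eqref{Interp} it equals $\dv F(v)+O(|D^2F|)$. Applying \eqref{Interp} to $w$ and its derivatives gives $D^kp=D^{k+1}w+O(|D^{k+2}w|)$ for $k=0,1,2$. The claim now follows from the chain rule and Lemma~\ref{LemMetric}.
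\end{proof}

\section{Construction of barriers}\label{Sect:Construction}
\subsection{An oscillation lemma}
Let $A,B$ be $n\times L$ matrices with nonnegative maximal minors. Fix $1\le u<L$, and let $D_q$ multiply the first $u$ coordinates by $q$. Put
\[
Z(q)=\det(AD_qB^T)=\sum_mZ_mq^m.
\]

\begin{lemma}\label{LemOsc}
Assume that $Z\not\equiv0$. Let $f$ be a vector without zero entries in the row space of $B$ such that $AD_{-1}f=0$. Let $j$ be the number of sign changes among its first $u$ entries. Then
\[
Z_{m+1}\le nZ_m\quad\text{for }m>j,\qquad Z_{m-1}\le nZ_m\quad\text{for }m\le j.
\]
\end{lemma}

\begin{proof}
We may assume that all maximal minors are positive. Indeed, let $T=(\eps^{(i-k)^2})_{i,k}$, which is totally positive and tends to the identity as $\eps\to0$. Replace $B,f,A$ by $BT,Tf,AT\Delta$, where the positive diagonal matrix $\Delta$ is defined by $\Delta D_{-1}Tf=T^{-1}D_{-1}f$. The hypotheses persist for small $\eps$, and the conclusion passes to the limit.

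Let $S^-$ count sign changes ignoring zeros, and let $S^+$ count them with the signs of the zeros chosen to maximize the count. By \cite{GK}, nonzero real vectors satisfy
\begin{align}\label{VD}
S^+\le n-1\ \text{ on the row space of }B,\qquad S^-\ge n\ \text{ on }\ker A.
\end{align}
We have $Z(q)=cq^{m_0}\prod_{i=1}^r(q+\gamma_i)$ with $m_0=\max(0,n-L+u)$, $m_0+r=\min(n,u)$ and $\gamma_i\ne0$. For each root $q\neq0$ there is a \emph{null vector}, that is, a vector $f'\ne0$ in the complex row space of $B$ with $AD_qf'=0$.

\emph{The $\gamma_i$ are positive.} The mean of $S^-(\re e^{\I\alpha}f')$ over $\alpha$ is $\pi^{-1}$ times the sum of the unsigned angles between consecutive nonzero entries of $f'$. Passing from $f'$ to $D_qf'$ changes at most one of these angles, and by at most $|\arg q|$. So \eqref{VD} forces $|\arg q|=\pi$.

\emph{The index of a null vector.} A real null vector has $S^-(D_qf')\le S^-(f')+1$. Hence \eqref{VD} gives $S^-(f')=S^+(f')=n-1$, and the entries $f'_u,f'_{u+1}$ are nonzero and of the same sign. We call the number of sign changes among the first $u$ entries the \emph{index} of $f'$. It lies in $\{m_0,\dots,m_0+r-1\}$ and is stable under small perturbations.

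\emph{The index increases strictly with $\gamma$.} Let $f',f''$ be real null vectors for the roots $-\gamma'$ and $-\gamma''$, where $\gamma=\gamma''/\gamma'>1$. For generic real $\nu$, let $\Sigma(\nu)$ count the sign changes among the first $u$ entries of $f'-\nu f''$. We apply \eqref{VD} to the two vectors
\[
f'-\nu f''\qquad\text{and}\qquad D_{-\gamma'}f'-\nu D_{-\gamma''}f'',
\]
which agree after position $u$. This gives
\[
\Sigma(\gamma\nu)\ge\Sigma(\nu)+1+\iota-\iota'\ge\Sigma(\nu),
\]
where $\iota,\iota'\in\{0,1\}$ indicate a sign change between positions $u$ and $u+1$ in the first and second vector. Iterating from small to large $|\nu|$, we see that the index of $f''$ is at least that of $f'$. If they are equal, then $\iota=0$ and $\iota'=1$ for all generic $\nu$. The first identity says that $f'_u/f''_u=f'_{u+1}/f''_{u+1}$, and the second that $f'_u/(\gamma f''_u)=f'_{u+1}/f''_{u+1}$. This is impossible.

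\emph{Conclusion.} Order the $\gamma_i$ increasingly. If they are distinct, then $\gamma_i$ has a null vector of index $m_0+i-1$. They are distinct for generic $A,B$, since the discriminant is nonzero for suitable matrices whose rows have disjoint supports. By taking limits, the statement about indices holds in general. Comparing with $f$, we get
\[
m_0+\#\{i\colon\gamma_i<1\}\le j+1,\qquad m_0+\#\{i\colon\gamma_i\le1\}\ge j.
\]
Now $Z_m/c$ is the elementary symmetric polynomial of degree $m_0+r-m$ in the $\gamma_i$. If $m>j$, every monomial of $Z_{m+1}$ omits some $\gamma_i\ge1$, and multiplying by it gives a monomial of $Z_m$. Each monomial of $Z_m$ arises at most $n$ times, so $Z_{m+1}\le nZ_m$. The second inequality follows in the same way from the $1/\gamma_i$.
\end{proof}

\subsection{Tilings with sine weights}
\begin{definition}
A function $\varphi(v)=s\cdot v+w(v)+\mathrm{const}$ is \emph{admissible} at centre $o$ and radius $R$ if $\min_j\theta_j(s)\ge N^{-2}$, $C\log^2N\le R\le N^2$ for a large constant $C$, and
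\[
|D^kw|\le c_0R^{1-k}\quad\text{on }B_s(o,2R),\qquad 0\le k\le4.
\]
\end{definition}

\begin{proposition}\label{PropSine}
For every admissible $\varphi$ there is a height model $H'$ with the following properties. The sites of $B_s(o,3R/2)$ are free and have the weights $X_\varphi$. With probability at least $1-N^{-\kappa}$ we have $|H'-\varphi|\le C\log^2N$ at all of them.
\end{proposition}

\begin{proof}
\emph{Step 1: the model.} By symmetry we may assume that $\theta_3(s)\ge\pi/3$. Cut off $w$ between the radii $7R/4$ and $2R$, and extend it by zero. By Lemma~\ref{LemMetric}, $\varphi$ has bounded gradient, and its derivative along rows is bounded below. After adding an integer to $\varphi$, we can choose an integer $n\asymp R$ with $n/3<\varphi<2n/3$ on $B_s(o,2R)$.

Let $t_-<t_+$ be the nearest rows on either side which miss this ball. The free sites of $H'$ are those with $t_-<t<t_+$ and $0<\varphi<n$, and they have the weights $X_\varphi$. At the other sites $H'$ equals $\lfloor\varphi\rfloor$, truncated to $[0,n]$. We fix a site $v\in B_s(o,3R/2)$ and bound $H'(v)$ from above.

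\emph{Step 2: a source on a slit.} Put $\lambda=C\log N$ and $\ell=C'\lambda$, with $C,C'$ large. Let the row of $v$ be $t=0$, and take as origin the point of this row at distance $4\ell$ to the right of $v$. From now on we let $s$ be the gradient of $\varphi$ at the origin, which changes the metric by a factor close to one. Then $|\nabla w|\le Cc_0|z|/R$. Here $z$ is an isometric complex coordinate in which the row is the real axis and $\{t>0\}$ is the upper half-plane.

Let $\mu$ be a fixed smooth probability density, rescaled to $[-\ell,\ell]$. On the closed upper and lower half-planes define, with the principal branch,
\begin{gather*}
U^\pm(z)=\int\log(z-\xi)\,\mu(\xi)\,d\xi,\qquad \rho=(\ell^2+|z|^2)^{1/2},\\
G^\pm=\lambda\Big(3\log R-\re U^\pm-\log(\ell+\rho)-\frac\rho R\Big)-\frac{\im U^\pm}{2\pi},\qquad \varphi^\pm=\varphi+G^\pm.
\end{gather*}
All points used below satisfy $|z|\le CR$. There we have
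\[
\lambda\le G^\pm\le C\log^2N,\qquad |D^kG^\pm|\le C\lambda\rho^{-k}\quad(k\ge1),
\]
and the $G^\pm$ extend across the axis with such bounds. On the axis, $\varphi^+=\varphi^-$ to the right of $[-\ell,\ell]$ and $\varphi^+=\varphi^--1$ to the left. Up to these constants the two functions continue each other smoothly.

We give the steps arriving at $t\le0$ the sine weights of $\varphi^-$, and the other steps those of $\varphi^+$. Let $\widetilde X$ be the resulting site weights. We claim that
\begin{align}\label{Source}
\widetilde X\ge X_\varphi\ \text{ off }[-2\ell,2\ell],\qquad \sum_{[-2\ell,2\ell]}\log(\widetilde X/X_\varphi)\ge\lambda.
\end{align}
The function $U^\pm$ is holomorphic, $\Delta\log(\ell+\rho)=\ell/\rho^3$, and $\rho$ is convex with $\Delta\rho\ge1/\rho$. Hence
\[
\cM_s(w+G^\pm)-\cM_sw\le-\frac{\lambda}{2R\rho}-\frac{\lambda\ell}{\rho^3}+\frac{Cc_0\lambda}{R\rho}+\frac{C\lambda^2}{\rho^3}.
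\]
The errors in Lemma~\ref{LemCons} are $O(R^{-2}+\lambda\rho^{-3})$. So the first claim holds if $c_0$ is small and $C'$ is large.

For the second claim, note that $l_1-l_2=-\pi|e_3|_sJ_\perp$, where $J_\perp$ is the component of $J$ normal to the rows. On the axis, $\widetilde X$ differs from $X_{\varphi^-}$ only through the last term in \eqref{Xphi}. Across the axis, the normal derivative of $\varphi^\pm$ jumps by $-2\pi\lambda\mu$ and the tangential derivative by $O(\mu)$. Since $\cA_s\le|e_3|_s$, on the segment we get
\[
\log(\widetilde X/X_\varphi)\ge|e_3|_s\big(\pi^2\lambda\mu-O(\mu+\lambda\ell^{-2}+R^{-1})\big).
\]
The sites have spacing $|e_3|_s\le1$, so summation gives \eqref{Source}.

\emph{Step 3: a network with a null vector.} Adding a small constant, we may assume that $g^\pm=\sin(\pi\varphi^\pm)$ does not vanish on $\Z^2$. A \emph{nodal interval} is a maximal run of lattice points in a row on which $\lfloor\varphi^\pm\rfloor$ is constant. The first points of the nodal intervals of a given level form a path with steps $(1,0)$ and $(1,1)$, and so do the last points.

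We keep the vertices with
\[
t_-\le t\le0,\ \ 0<\varphi^-<n\qquad\text{or}\qquad 0\le t\le t_+,\ \ -1<\varphi^+<n.
\]
A vertex next to a side wall may have lost one of its two predecessors. The other one then has the same sign of $g^\pm$, and we change the weight of its edge so that \eqref{Transfer} still holds. We complete the network as follows.
\begin{itemize}
\item For each of the $n$ nodal intervals of row $t_-$ we add a source, joined to the points of the interval with weights $|g^-|$.
\item For each of the $n$ sign changes in row $t_+$ we add a sink, joined to the two adjacent points with weights $1/|g^+|$.
\item Let $S$ be the union of the $k\le C\ell$ nodal intervals of $g^-$ in row $0$ which meet $[-2\ell,2\ell]$. It is also a union of $k+1$ nodal intervals of $g^+$. We split each vertex of $S$ into an incoming and an outgoing copy, and insert auxiliary vertices $0,\dots,k$ between them. The incoming copies of the $i$th interval of $g^-$ are joined to vertex $i$, and the leftmost incoming copy also to vertex $0$, with weight one. Vertex $i$ is joined to the outgoing copies of the $(i+1)$st interval of $g^+$.
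\end{itemize}
The network is planar. Its \emph{middle row} consists of the auxiliary vertices and the vertices of row $0$ outside $S$. Let $B$ and $A$ be the matrices of path weights from the sources to the middle row and from the middle row to the sinks, and let $u$ be the position of the auxiliary vertex $0$.

Propagating $g^-$ to the middle row gives a vector $f$ without zero entries in the row space of $B$. We choose the weights leaving the auxiliary vertex $i$ to be $|g^+|/|f_{u+i}|$. Then $D_{-1}f$ propagates to $g^+$, which is annihilated by the sinks. Thus $AD_{-1}f=0$.

Let $Y$ be the height model of $n$ disjoint paths from the sources to the sinks. Such paths exist: follow the last points of the nodal intervals to the left of $S$, and the first points of the others, avoiding the auxiliary vertex $0$. By the Lindstr\"om--Gessel--Viennot lemma, $Z_m$ is the weight of the configurations with $m$ paths among the first $u$ vertices of the middle row. Lemma~\ref{LemOsc} applies with $j=\varphi(v)+O(\log^2N)$. It gives some $l\in\{j,j+1\}$ with
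\begin{align}\label{Level}
Z_l>0,\qquad Z_{l+1}\le nZ_l.
\end{align}
Indeed, take $l=j+1$ if $Z_{j+1}>0$, and $l=j$ otherwise.

\emph{Step 4: comparison.} The \emph{hole} consists of the faces in row $0$ between the two vertices adjacent to $S$. Let $H''$ be the height model which agrees with $Y$ outside the hole, and has the ordinary lattice with weights $X_\varphi$ inside. Let $v'$ be the leftmost site of the hole, and let $W_m$ be the weight of the event $H''(v')=m$.

Take a configuration $H''$ with $H''(v')=m$ and a configuration $Y$ counted by $Z_l$. At the sites adjacent to the hole we have $H''\ge m-C$, because heights increase along rows. There we also have $Y\le l+k+C$, because at most $k+1$ paths cross $S$. So if $m>l+k+C$, these sites belong to $\{H''-1>Y\}$.

Let $\mathcal C$ be the union of the hole and the components of this set adjacent to it. It contains no site with a prescribed value. We form two new configurations:
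\[
(H''-1\text{ on }\mathcal C,\ Y\text{ elsewhere})\qquad\text{and}\qquad(Y+1\text{ on }\mathcal C,\ H''\text{ elsewhere}).
\]
They are counted by $W_{m-1}$ and $Z_{l+1}$, and the map is injective. Outside the hole the product of the two weights is unchanged. Raising the faces of the hole in the network changes only the edges on its boundary, so it multiplies the weight by $\prod\widetilde X$. Lowering them in $H''$ divides the weight by $\prod X_\varphi$. By \eqref{Source} and \eqref{Level},
\[
e^\lambda W_mZ_l\le W_{m-1}Z_{l+1},\qquad\text{hence}\qquad W_m\le ne^{-\lambda}W_{m-1}.
\]
Thus $H''(v)\le H''(v')\le\varphi(v)+C\log^2N$ outside an event of probability $n^2e^{-\lambda}$.

It remains to compare $H'$ with $H''$. Consider the free sites of $H'$ which are at least a few lattice steps inside the boundary of the network. There the weights of $H''$ are at least those of $H'$, by \eqref{Source}. At the adjacent sites we have $H'\le H''+C$, for the following reasons. Near the rows $t_\pm$ the two functions are within $O(1)$ of the truncations of $\varphi$ and $\varphi^\pm\ge\varphi$. Near the left walls $H'\le C$ and $H''\ge0$. Near the right walls $H'\le n$ and $H''\ge n-C$. By monotonicity, $H'(v)$ is stochastically smaller than $H''(v)+C$.

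For the lower bound we replace $\lambda$ by $-\lambda$ in $G^\pm$, put the slit to the left of $v$, and take for $v'$ the rightmost site of the hole. The inequalities in \eqref{Source} and in Step~4 are then reversed, and we use the second inequality of Lemma~\ref{LemOsc}. A union bound over $v$ finishes the proof.
\end{proof}

We now return to the uniformly random height function $H$.

\begin{proposition}\label{MaxPrinciple}
There is $E_0=C\log^2N$ with the following property. Let $\varphi$ be admissible, with $\cM_sw\le-R^{-2}$ on $B_s(o,2R)$. Then, with probability at least $1-N^{-\kappa}$, every compact set $V\subset B_s(o,R)$ satisfies
\[
\max_V\,(H-\varphi)\le E_0+\max_{\partial V\cup(V\setminus\Omega)}(H-\varphi).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{LemCons} we have $X_\varphi\ge1$ on $B=B_s(o,3R/2)$. Let $H'$ be as in Proposition~\ref{PropSine}, independent of $H$, and let $E'$ be the error bound given there.

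Fix a site $v\in B$ and an integer $m$. Consider the event that $H(v)>\varphi(v)+m+E'$ and that $v$ lies in a component of $\{H>H'+m\}$ contained in $\Omega\cap B$. Swapping $H$ and $H'+m$ on this component is injective and does not decrease the probability, because $X_\varphi\ge1$. It produces a configuration with $H'(v)>\varphi(v)+E'$. So the event has probability at most $N^{-\kappa}$.

Only polynomially many pairs $(v,m)$ matter. Hence, with high probability, every site of $B$ with $H-\varphi>m+E'$ is joined to the complement of $\Omega\cap B$ by a lattice path on which $H-\varphi\ge m-E'-C$. A path starting next to a point of $V$ passes within one step of $\partial V\cup(V\setminus\Omega)$. This gives the claim with $E_0=2E'+C$.
\end{proof}

\section{Proof of the main result}\label{Sect:Proof}
\subsection{The scale of smoothness}
Let $\cL\subset\Omega$ be the open set where $h$ is smooth with gradient in $\cT^\circ$. We equip it with the Riemannian metric $|\cdot|_{\nabla h}$. By Lemma~\ref{LemMetric}, the linearization of $\cM_s$ at $h$ is $\det L_p$ times the Laplacian of this metric. In particular, the functions $\theta_j(\nabla h)$ are harmonic.

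Every component of $\cL$ is simply connected. Indeed, on a Jordan curve in $\cL$ the angles are at least some $\eta>0$. Comparing $h$ with its small translates in the directions $e_j$ gives the same bound inside the curve. There $h$ minimizes a smooth uniformly convex functional, and so it is smooth. No component is conformally equivalent to $\C$, since the $\theta_j$ would then be constant and the component would be a bounded Euclidean domain.

Thus every component carries a hyperbolic metric, and we define $r$ by
\[
|\cdot|_{\nabla h(y)}=r(y)\,|\cdot|_{\mathrm{hyp}}\quad\text{for }y\in\cL,\qquad r=0\quad\text{off }\cL.
\]

\begin{lemma}\label{LemKoebe}
\textup{(a)} If $B_s(y,R)\subset\cL$ and $|\nabla h-s|_s\le c_0$ on this ball, then $r(y)\ge cR$.

\textup{(b)} Let $y\in\cL$, $s=\nabla h(y)$ and $r=r(y)$. Then $B_s(y,cr)\subset\cL$. On this ball $r(\cdot)\asymp r$ and $|D^kh|\le Cr^{1-k}$ for $2\le k\le4$. A function whose hyperbolic derivatives of order at most $4$ are bounded by one satisfies $|D^kf|\le Cr^{-k}$ there for $k\le4$.
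\end{lemma}

\begin{proof}
In the situation of (a) the equation for $h$ is uniformly elliptic. Interior estimates give $|D^kh|\le C_kR^{1-k}$ on the half ball, and provide a conformal chart there with derivative $\asymp1/R$ and $k$th derivatives $O(R^{-k})$. The Schwarz lemma gives (a).

For (b), note that $\theta_1$ and $\pi-\theta_1$ are positive harmonic functions, so $|\nabla\theta_1|\le C\sin\theta_1/r$. In the local metric the Hessian of $h$ is symmetric and traceless. Its norm is therefore the length of the image of the unit vector $e_1/\sin\theta_1$, and $|D^2h|\le C/r$. So the slope moves with bounded speed along hyperbolic geodesics. By Lemma~\ref{LemMetric} it stays within $c_0$ of $s$ on a hyperbolic disc of fixed radius around $y$.

On this disc the identity map to $(\R^2,|\cdot|_s)$ is uniformly quasiconformal, and hence quasisymmetric on the half disc \cite[Ch.~3]{AIM}. The half disc thus lies between two balls around $y$ of comparable radii $\asymp R$. The estimates of the first paragraph apply on the smaller ball. In the chart given there, the uniformizing coordinate is a bounded univalent function whose image contains a disc of fixed radius. Koebe's distortion theorem and Cauchy's estimates give $r\asymp R$ and the remaining claims.
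\end{proof}

\begin{lemma}\label{LemPsi}
There is a function $\psi\ge0$ on $\cL$ with $\Delta_{\mathrm{hyp}}\psi=-1$ on $\{r\ge1\}$, such that $\psi$ and its hyperbolic derivatives of order at most $4$ are $O(\log N)$.
\end{lemma}

\begin{proof}
Choose $0\le\chi\le1$ with bounded hyperbolic derivatives, equal to one on $\{r\ge1\}$ and supported within hyperbolic distance one of this set. On the support $r\ge c$, and $\cA_s\le1$ for every $s$. So the support has hyperbolic area $O(N^2)$.

Let $\psi$ be the Green potential of $\chi$. Among sets of a given area $a$, the integral of the Green function is largest for a hyperbolic disc around the pole, where it is $O(\log(2+a))$. Hence $\psi\le C\log N$. The derivatives are bounded by interior estimates.
\end{proof}

We set $\psi=0$ off $\cL$.

\subsection{Doubling of variables}
We choose successively, with large constants,
\[
E_1=CE_0,\qquad E=CE_1\log N,\qquad K_0=CE_1\log^2N,\qquad K=CK_0.
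\]
Thus $K=O(\log^4N)$ and $E/K\to0$. Define
\[
F(s)=-\sum_j\log\sin\theta_j(s),\qquad\Lambda(d)=\max_{s\in\cT^\circ}\big(s\cdot d-KF(s)\big),
\]
and let
\begin{align}\label{DefM}
M=\sup\big\{H(x)-h(y)-\Lambda(x-y)\colon x,y\in\R^2,\ |x-y|\le N^2\big\}.
\end{align}
In this section $x,y$ denote points of the plane. Since $\Lambda(0)\le0$, it suffices to prove that $M\le CK\log N$ with high probability.

If $x$ or $y$ lies outside $\Omega$, then $H$ and $h$ agree at that point, and so
\[
H(x)-h(y)\le\max_{s\in\cT}s\cdot(x-y)\le\Lambda(x-y)+CK\log N.
\]
For the last step take $s$ at distance about $N^{-2}$ from the boundary of $\cT$. We may therefore assume, aiming at a contradiction, that
\begin{align}\label{Gap}
H(x)-h(y)-\Lambda(x-y)\le M-2K\quad\text{if }x\notin\Omega\text{ or }y\notin\Omega.
\end{align}
We work on the event that the conclusion of Proposition~\ref{MaxPrinciple} holds for all the barriers used in the next two lemmas. These come from two deterministic families of polynomial size.

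\begin{lemma}\label{LemThin}
There are sites $x_0,y_0\in\Omega$ with $r(y_0)<K_0$ and
\begin{align}\label{NearMax}
H(x_0)-h(y_0)-\Lambda(x_0-y_0)\ge M-E.
\end{align}
\end{lemma}

\begin{proof}
The functions $H,h,\Lambda$ are Lipschitz, so some pair of sites attains $M$ up to $O(1)$. Let $d$ be their difference. Let $y_0$ maximize $H(y+d)-h(y)-E_1\psi(y)$ over all sites $y$, call the maximum $m$, and put $x_0=y_0+d$. Then \eqref{NearMax} holds by Lemma~\ref{LemPsi}, and $x_0,y_0\in\Omega$ by \eqref{Gap}.

Suppose that $r=r(y_0)\ge K_0$. Let $s=\nabla h(y_0)$ and $R=cr$, and put
\[
\varphi=h+E_1\psi+\eta E_1|\cdot-y_0|_s^2/R^2
\]
with $c$ and $\eta$ small constants. By Lemmas~\ref{LemKoebe} and~\ref{LemPsi}, $\varphi$ is admissible at centre $y_0$ and radius $R$. The angles are at least $c/N$ because the ball lies in $\Omega$. Linearizing at $h$, we find
\[
\cM_sw\le-cE_1r^{-2}+C\eta E_1R^{-2}+C(E_1\log N)^2r^{-3}\le-R^{-2}.
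\]
We apply Proposition~\ref{MaxPrinciple} to the translate of $\varphi$ by $d$. This barrier is determined by the two sites $x_0,y_0$.

The function $H(\cdot+d)-\varphi$ equals $m$ at $y_0$, and is at most $m+C-\eta E_1$ on $\partial B_s(y_0,R)$. At points $y$ with $y+d\notin\Omega$ it is at most $m+E-2K$, by \eqref{Gap}. This is a contradiction once $\eta E_1>E_0+C$.
\end{proof}

The next lemma contradicts the previous one, and so completes the proof of Theorem~\ref{Main}.

\begin{lemma}\label{LemThick}
If the sites $x_0,y_0\in\Omega$ satisfy \eqref{NearMax}, then $r(y_0)\ge cK$, with $c$ an absolute constant.
\end{lemma}

\begin{proof}
\emph{Step 1: choice of a slope.} Let $d_0=x_0-y_0$ and $s_0=\nabla\Lambda(d_0)$. From $d_0=K\nabla F(s_0)$ we get $\theta_j(s_0)\ge c/N$. Put
\[
\|p\|^2=\sum_j\Big(\frac{p\cdot e_j}{\sin\theta_j(s_0)}\Big)^2,
\]
and let $\|\cdot\|_*$ be the dual norm. Since $(-\log\sin)''=\sin^{-2}$, the value $F(s_0+p)$ exceeds the tangent plane at $s_0$ by at least $c\min(\|p\|^2,\|p\|)$. By duality,
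\begin{align}\label{Cap}
\Lambda(d_0+d)\le\Lambda(d_0)+s_0\cdot d+C_1\|d\|_*^2/K\qquad\text{for }\|d\|_*\le cK.
\end{align}

Let $y_1$ minimize $h(y)-s_0\cdot y+2C_1\|y-y_0\|_*^2/K$ on the ball $\|y-y_0\|_*\le cK$. By \eqref{DefM} with $x=x_0$, together with \eqref{NearMax} and \eqref{Cap}, we have $\|y_1-y_0\|_*^2\le EK/C_1$. On this ball, minimality gives
\begin{align}\label{Touch}
h(y)\ge h(y_1)+s\cdot(y-y_1)-2C_1\|y-y_1\|_*^2/K
\end{align}
for a slope $s$ with $\|s-s_0\|\le C\sqrt{E/K}$. The sines of the angles of $s$ and $s_0$ are therefore comparable. It follows that $|\cdot|_s\le C\|\cdot\|_*$ and $\|e_j\|_*\le C|e_j|_s$.

By symmetry we may assume that $\theta_3(s)\ge\pi/3$. We use orthonormal coordinates $z=(\xi,\tau)$ for $|\cdot|_s$, with $\xi$ increasing to the right along rows, and put
\[
u(z)=H(x_0+z)-H(x_0)-s\cdot z,\qquad w(z)=h(y_1+z)-h(y_1)-s\cdot z.
\]
We apply \eqref{DefM} and \eqref{Cap} to $x=x_0+(\xi,\tau)$ and $y=y_1+(\delta,\tau)$. We then subtract the inequality
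\[
H(x_0)-h(y_1)\ge M+\Lambda(d_0)+s_0\cdot(y_0-y_1)-E,
\]
which follows from \eqref{NearMax} and the choice of $y_1$. For a small constant $c_1$ this gives
\begin{align}\label{Row}
u(\xi,\tau)\le w(\delta,\tau)+C_2(\xi-\delta)^2/K+C_2E,\qquad|\xi|,|\delta|\le c_1K.
\end{align}
By \eqref{Gap}, we may subtract $2K$ on the right if $x\notin\Omega$ or $y\notin\Omega$. Increasing $C_2$, we also get from \eqref{Touch} that
\begin{align}\label{Below}
w(\delta,\tau)\ge-C_2\delta^2/K-C_s\tau^2\qquad\text{for }|\delta|\le c_1K\text{ and small }\tau.
\end{align}
The constant $C_s$ and the range of $\tau$ may depend on $s$.

\emph{Step 2: an upper bound.} Define
\[
\Gamma(\tau)=\min_{|\delta|\le c_1K}\big(w(\delta,\tau)+4C_2\delta^2/K\big).
\]
Call $\tau$ \emph{bad} if some minimizer $\delta$ has $|\delta|=c_1K$ or $y_1+(\delta,\tau)\notin\Omega$. The bad times form a closed set. By \eqref{Below}, $\Gamma(0)=0$ with unique minimizer $\delta=0$. Also $y_1\in\Omega$, since otherwise \eqref{Row} would give $u(0)<0$. So $0$ is not bad.

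Let $R=\eps K$ with a small absolute constant $\eps$. Let $[\tau_-,\tau_+]\ni0$ be the largest subinterval of $[-R,R]$ without bad times in its interior. We claim that on this interval
\begin{align}\label{Semi}
\Gamma(\tau)\le20C_2\tau^2/K.
\end{align}
Otherwise, say, $\Gamma(\tau_1)>P(\tau_1)$ for some $\tau_1>0$, where $P(\tau)=20C_2\tau^2/K+\eta\tau$ and $\eta>0$ is small. The function $\Gamma-P$ vanishes at $0$, and by \eqref{Below} it is positive just to the left of $0$. So it has a local minimum at a time which is not bad.

At a corresponding point of $\Omega$, the function $P(\tau)-4C_2\delta^2/K+\text{const}$ touches $w$ from below. Its gradient is at most $c_0$ if $c_1$ and $\eps$ are small. Since $\frac12I\le\sa\le2I$, it satisfies $\cM_s>0$, which contradicts \eqref{EL}. This proves \eqref{Semi}.

Taking a minimizer $\delta$ in \eqref{Row}, we obtain
\begin{align}\label{Upper}
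u(\xi,\tau)\le\Gamma(\tau)+2C_2(\xi^2-\delta^2)/K+C_2E.
\end{align}
In particular, $u\le a:=23C_2\eps^2K$ on $[-R,R]\times[\tau_-,\tau_+]$.

\emph{Step 3: a lower bound.} Consider the function
\[
\Theta(\xi,\tau)=\tfrac15\Big(e^{\pi\tau/2}\cos\tfrac{\pi\xi}2-e^{-\pi/2}+\tfrac1{10}(\xi^2+\tau^2-2)\Big).
\]
It has $\Delta\Theta=\frac2{25}$ and $\Theta(0)>\frac1{10}$. On the square $[-1,1]^2$ it is at most one, and it is nonpositive on the three sides other than $\tau=1$.

Put $b=20a$, and call $\tau$ \emph{low} if $u(\xi,\tau)\le-b$ for all $|\xi|\le R$. If $\eps$ is small, every bad endpoint $\tau_\pm$ is low, by \eqref{Semi} and \eqref{Upper} together with the gain of $2K$ outside $\Omega$.

We claim that no $\tau_1\in[\tau_-,\tau_+]$ is low. Suppose that one is, say with $\tau_1\ge0$, and let
\[
\Phi(z)=a-(a+b)\Theta(z/R),\qquad V=[-R,R]\times[\tau_-,\tau_1].
\]
Then $\Phi\ge-b$ on $V$, and $\Phi\ge a$ where $|\xi|=R$ or $\tau=-R$. Either $\tau_-=-R$ or $\tau_-$ is low, so $u\le\Phi$ on $\partial V$. The same inequality holds at the points of $V$ with $x_0+z\notin\Omega$.

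Since $(a+b)/R=O(\eps)$, the function $s\cdot z+\Phi$ is admissible at centre $x_0$ and radius $2R$, and $\cM_s\Phi\le-c(a+b)R^{-2}$. Rounding $s$ to a net of mesh $N^{-C}$ changes it by $o(1)$, so these barriers may be taken from a family of polynomial size. Proposition~\ref{MaxPrinciple} gives
\[
0=u(0)\le\Phi(0)+E_0+1\le-a+E_0+1<0,
\]
which proves the claim.

The claim has three consequences. First, $[\tau_-,\tau_+]=[-R,R]$. Second, $\Gamma\ge-a-b$ on this interval by \eqref{Upper}, and hence
\begin{align}\label{Lower}
w\ge-C\eps^2K\qquad\text{on }Q=[-R,R]^2.
\end{align}
Third, $w(z)\ge K$ at every $z\in Q$ with $y_1+z\notin\Omega$. Otherwise the row through $z$ would be low, by \eqref{Row} with the gain of $2K$.

\emph{Step 4: flatness.} Let $\eta>0$ be a small absolute constant, to be fixed below. We claim that $w<\eta R$ on $B_s(0,R/4)$ if $\eps$ is small in terms of $\eta$.

Let $\widetilde w=w+C\eps^2K$, which is nonnegative on $Q$ by \eqref{Lower}. Suppose that $w\ge\eta R$ at some point of the ball. The function $h$ increases along rows, and the slope $s$ along rows is at most $2$. So $\widetilde w\ge\eta R/2$ on a row segment of length $\eta R/4$.

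We compare $\widetilde w$ with two strict subsolutions of small amplitude. By \eqref{EL} they cannot touch it from below over $\Omega$, and they cannot touch elsewhere because $w\ge K$ there. The first is a small multiple of $\eta R\,\Theta$, rescaled to a square which has the segment as its side $\tau=1$. It shows that $\widetilde w\ge c\eta R$ on a disc of radius $c\eta R$, centred at some $z_0$ with $|z_0|\le R/3$. The second is $c(\eta)R\,(R/|z-z_0|-2)$ on the annulus between this disc and the circle $|z-z_0|=R/2$. It shows that $\widetilde w(0)\ge c(\eta)R$. But $\widetilde w(0)=C\eps R$, a contradiction for small $\eps$.

Hence $|w|\le\eta R$ on $B_s(0,R/4)$, and in particular $B_s(y_1,R/4)\subset\Omega$. We now use Savin's theorem \cite[Thm.~1.1]{Sa}. It concerns a degenerate elliptic equation $\mathcal F(D^2w,\nabla w)=0$ which is solved by $0$ and is $C^2$ and uniformly elliptic near the origin. It states that a viscosity solution on the unit ball with sufficiently small supremum is $C^{2,\alpha}$ on the half ball, with norm as small as we wish. The threshold depends only on the bounds for $\mathcal F$ near the origin and on the required norm.

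We apply it to $w$, rescaled to the unit ball, with $\mathcal F=\zeta(\nabla w)\,\sa(\nabla w):D^2w$. Here $\zeta$ is a cutoff equal to one near the origin. By Lemma~\ref{LemMetric} the threshold is uniform in $s$, and this fixes $\eta$. We conclude that $B_s(y_1,R/8)\subset\cL$, with $|\nabla h-s|_s\le c_0$ there. Finally, $|y_0-y_1|_s\le C\sqrt{EK}\le R/16$, so Lemma~\ref{LemKoebe}(a) gives $r(y_0)\ge cR$.
\end{proof}

\section{Results on arctic curves}\label{Sect:Arctic}
Theorem~\ref{Main} shows that every frozen facet of $h$ is present in the random tiling, up to a height error of $O(\log^5N)$. It cannot be frozen exactly in general, since a single defect in the boundary values can send a path across the facet. For a frozen corner this does not happen, and we can locate the first path with the expected exponent $1/3$.

Fix $c>0$. Let $g$ be a $C^2$ function on an interval $\mathcal I$ of length $cN$, with $0\le g'\le1$ and $g''\ge c/N$. We call its graph a \emph{corner arc} if the following hold for every $t\in\mathcal I$.
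\begin{itemize}
\item The disc of radius $cN$ around $(t,g(t))$ lies in $\Omega$, and
\[
h(t,x)\ge cN^{-1/2}(x-g(t))^{3/2}\qquad\text{for }0\le x-g(t)\le cN.
\]
\item The limit shape vanishes on $\Omega_t$. Here $\Omega_t$ is the component, adjacent to $(t,g(t))$, of the part of $\Omega$ to the left of the tangent line at this point.
\end{itemize}
The arctic arcs in the corners of a hexagon are the basic example. For natural polygons, strict convexity and the exponent $3/2$ at generic points of the arctic curve are proved in \cite[Sect.~1.3]{ADPZ}. Nothing is required of the rest of $\Omega$.

\begin{theorem}\label{ThmArctic}
Let $g$ define a corner arc, and let $N$ be large in terms of $c$ and $\kappa$. With probability at least $1-N^{-\kappa}$, every site $(t,x)$ with $t$ in the middle half of $\mathcal I$ and $|x-g(t)|\le cN/2$ satisfies
\begin{align*}
H(t,x)&=0\quad\text{if }x\le g(t)-N^{1/3}\log^8N,\\
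H(t,x)&>0\quad\text{if }x\ge g(t)+N^{1/3}\log^4N.
\end{align*}
\end{theorem}

\begin{proof}
The second claim is immediate from Theorem~\ref{Main}. That theorem also gives $H\le j$ next to the segments of tangent lines bounding the $\Omega_t$, with an integer $j=O(\log^5N)$. Moreover, $H\ge0$ on $\Omega_t$, because $H$ increases along rows and vanishes on the part of $\partial\Omega$ bounding $\Omega_t$.

We use the following estimate. Let $V\subset\Omega$ lie to the left of a line $\mathsf L$ with slope in $[0,1]$, and let it extend over at most $T\le N$ rows. Condition on the heights outside $V$. Suppose that the adjacent heights are at most $j$ along $\mathsf L$ and at most $0$ elsewhere. Then with high probability $H\le0$ in $V$ at distance $Cj\sqrt{T\log N}$ or more from $\mathsf L$.

To see this, take $j$ independent Bernoulli bridges whose endpoints lie on parallel lines to the left of $\mathsf L$, spaced $C\sqrt{T\log N}$ apart. By Hoeffding's inequality, each stays within a third of the spacing from its line with high probability. They are then disjoint, and their height function dominates the given boundary values. Conditioned on being disjoint they form a uniform tiling, so monotonicity gives the estimate.

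Applied to $V=\Omega_t$, the estimate shows that $H(t,x)\le0$ for $x\le g(t)-D$, with $D=N^{1/2}\log^6N$. Suppose that this is known for some $D$ on an interval of times. At time distance $C\sqrt{DN}$ from $t$, the tangent line at $t$ lies at least $D$ to the left of the curve. We apply the estimate to the parallelogram of width $2D$ to the left of this tangent segment. This replaces $D$ by
\[
Cj\,(\log N)^{1/2}(DN)^{1/4},
\]
and shortens the interval by $O(\sqrt{DN})$. After $O(\log\log N)$ steps we have $D\le N^{1/3}\log^8N$, and the total loss in length is $o(N)$.
\end{proof}

\begin{remark}
Our results concern the uniform measure. We do not prove the analogue of \eqref{Formula} for the periodic weights considered in \cite{BB23}, \cite{P}. The penalty $F$ keeps the slope in Lemma~\ref{LemThick} away from the boundary of the Newton polygon, but it cannot keep it away from an interior slope belonging to a smooth phase. The height of a smooth facet would have to be controlled by an additional argument.
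\end{remark}

\end{document}
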